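\documentclass[a4paper,reqno,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\usepackage[a4paper,scale={0.77,0.76}]{geometry}
\usepackage{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newcommand{\bbE}{\mathbb E}
\newcommand{\bbP}{\mathbb P}
\newcommand{\E}{\mathrm E}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\N}{\mathbb N}
\newcommand{\bbT}{\mathbb T}
\newcommand{\sZ}{\mathscr Z}
\newcommand{\cU}{\mathcal U}
\newcommand{\sA}{\mathsf A}
\newcommand{\sB}{\mathsf B}
\newcommand{\st}{\mathsf t}
\newcommand{\ind}{\mathbf 1}
\newcommand{\dd}{\mathrm d}
\newcommand{\ve}{\varepsilon}
\renewcommand{\theta}{\vartheta}

\begin{document}
\title[Supercritical polymers and the Stochastic Heat Flow]{On the approximation of supercritical directed polymers by the Critical $2d$ Stochastic Heat Flow}
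\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The Critical $2d$ Stochastic Heat Flow (SHF) is the scaling limit of the planar directed polymer at inverse temperature $\hat\beta\sqrt{\pi/\log N}$, for $\hat\beta$ in a vanishing window around $1$. We show that it still describes the polymer well inside the supercritical phase. Let $1<\hat\beta<\sqrt2$, and consider the normalised mass that the SHF, with parameter of order $\log N$, gives to a ball of radius $N^{-1/2}$. Its logarithm and the logarithm of the partition function are both polynomially large. We prove that they can be coupled so that their difference tends to zero in $L^1$, and that the value $\sqrt2$ cannot be increased. In the critical window we obtain convergence to the SHF at rate $N^{-1+o(1)}$.
\end{abstract}
\maketitle

\section{Introduction}

The Critical $2d$ Stochastic Heat Flow (SHF) of Caravenna, Sun and Zygouras \cite{CSZ23} is a family of random measures that gives a meaning to the planar heat equation with multiplicative space-time white noise; see \cite{CSZ24} for a review. It arises from the directed polymer, which we now recall.

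Let $S$ be the random walk with steps uniform on $\{\pm\frac12\}^2$. This is the simple random walk in rotated coordinates, and at time $n$ it lives on $\Z^2+(\frac n2,\frac n2)$. Write $q_n$ for its $n$-step kernel and $P^nf=q_n*f$. Let $(\omega_{n,x})$ be i.i.d., centred and of variance one. \emph{We assume throughout that they are bounded or Gaussian.} Put $w_{n,x}=e^{\beta\omega_{n,x}}/\bbE[e^{\beta\omega}]$ and
\[
Z_{m,n}(x,y)=\E\Big[\prod_{i=m+1}^n w_{i,S_i}\,\ind_{\{S_n=y\}}\,\Big|\,S_m=x\Big].
\]
Set $Z_N(x)=\sum_yZ_{0,N}(x,y)$ and $Z_N(\varphi,\psi)=\sum_{x,y}\varphi(x)Z_{0,N}(x,y)\psi(y)$. We measure the strength of the disorder by the \emph{crossover time}
\begin{equation}\label{T}
T:=e^{\pi/\sigma^2-\alpha},\qquad \sigma^2:=\mathrm{Var}(w_{n,x}),\qquad
\alpha:=\lim_{N\to\infty}\Big(\pi\sum_{n=1}^Nq_{2n}(0)-\log N\Big).
\end{equation}

\begin{theorem}[\cite{CSZ23}]\label{thm:CSZ}
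If $N\to\infty$ and $\log(N/T)\to\theta\in\R$, then $N^{-1}\sum_{x,y}Z_{0,N}(x,y)\,\delta_{(x,y)/\sqrt N}$ converges in law, for the vague topology, to a random measure $\sZ^\theta(\dd x,\dd y)$ whose law depends only on $\theta$.
\end{theorem}

This measure is the SHF between times $0$ and $1$, in our coordinates. (The weight at time $N$ is omitted in \cite{CSZ23}. Including it multiplies a partition function by a factor of conditional mean one and variance at most $\sigma^2\to0$.) We write $\sZ^\theta(\varphi)=\iint\varphi(x)\sZ^\theta(\dd x,\dd y)$, and $\cU_B$ for the uniform density on an open ball $B$.

At fixed $\theta$ the SHF is by now understood in some detail. Liu and Zygouras \cite{LZ24} found the growth of the integer moments of $\sZ^\theta(\cU_B)$ as $B$ shrinks. Later works treated all real moments \cite{LX26}, the fluctuations of the logarithm \cite{GT26}, intermittency \cite{GN26} and the associated KPZ process \cite{KPZ26}. Convergence to the SHF has been extended to other models \cite{T24,DHP26}, again at fixed $\theta$.

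The strong coupling behaviour of the $(2+1)$-dimensional KPZ class is expected only when $N\gg T$. If $\beta\sim\hat\beta\sqrt{\pi/\log N}$, then
\[
N=T^{\hat\beta^2+o(1)},\qquad \log(N/T)=(1-\hat\beta^{-2}+o(1))\log N,
\]
so the supercritical phase $\hat\beta>1$ of \cite{CSZ17} lies far outside Theorem \ref{thm:CSZ}. The results available there concern orders of magnitude: the free energy \cite{BL17,BN26}, and truncated or fractional moments, which decay exponentially in $N/T$ \cite{BCT25,BTZ26}. They do not say whether the law of a supercritical polymer is that of the SHF at large $\theta$.

Our aim is to show that it is, and to find how far this extends. Let $W_1(X,Y)$ be the infimum of $\bbE|X-Y|$ over couplings, and let $\bar Z_N(B)$ be the average of $Z_N(\cdot)$ over $B\cap\Z^2$.

\begin{theorem}\label{thm:main}
Fix $\epsilon\in(0,1)$ and let $\theta=\log(N/T)$. As $\beta\to0$, uniformly over even $N\in[\epsilon T,T^{2-\epsilon}]$,
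\begin{equation}\label{eq:main}
W_1\Big(\log Z_N(0),\ \log\sZ^\theta\big(\cU_{B(0,1/\sqrt N)}\big)\Big)\longrightarrow0 .
\end{equation}
More generally, fix $d\in\N$. Uniformly over such $N$ and over balls $B_1,\dots,B_d$ with centres in $\Z^2$ and radii in $[1,N]$,
\[
W_1\Big(\big(\log\bar Z_N(B_i)\big)_{i\le d},\ \big(\log\sZ^\theta(\cU_{B_i/\sqrt N})\big)_{i\le d}\Big)\longrightarrow0 .
\]
\end{theorem}

This covers all $1<\hat\beta<\sqrt2$. Taking a ball of radius $\sqrt N$, we see that the law of the averaged partition function depends asymptotically on the single parameter $N/T$. Any limit theorem for the logarithm of the SHF as $\theta\to\infty$, on a scale bounded below, is therefore also a theorem about these polymers. The range is optimal.

\begin{theorem}\label{thm:lower}
Let $Z^{\rm G}$ and $Z^\pm$ be the partition functions with Gaussian and with $\pm1$ disorder, tuned to the same $\sigma^2$. For every $\epsilon\in(0,1)$ and all small $\sigma$, there is an even $N\le T^{2+\epsilon}$ such that
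\[
\bbE\log Z_N^{\rm G}(0)-\bbE\log Z_N^{\pm}(0)\ge T^{\epsilon/2}.
\]
In particular, \eqref{eq:main} fails if $T^{2-\epsilon}$ is replaced by $T^{2+\epsilon}$.
\end{theorem}

Theorem \ref{thm:main} rests on a quantitative form of Theorem \ref{thm:CSZ}. Fix $\eta\in(0,\frac1{100}]$ and $A\ge3$, and let $r\in[T^{20\eta},\sqrt T]$. Call a pair $(\varphi,\psi)$ of positive $C^2$ functions on $\R^2$ \emph{$r$-regular} if, for some $x_0\in\Z^2$,
\begin{gather}
|\nabla^j\log\varphi|\le Ar^{-j},\qquad |\nabla^j\log\psi|\le AT^{-j/2}\qquad(j=1,2),\label{R1}\\
|\log\varphi(x)-\log\varphi(y)|\le A\log T+T^{\eta-1/2}|x-y|,\label{R2}\\
\varphi(x)\psi(x)\le\exp\big(T^A-T^{-A}|x-x_0|\big)\,\varphi(x_0)\psi(x_0).\label{R3}
\end{gather}
An example with $r=\sqrt T$ is $\varphi(x)=\exp(-\sqrt{1+|x|^2/T})$, $\psi=1$. Put
\[
\sZ_N^\theta(\varphi,\psi)=N\iint\varphi(\sqrt Nx)\,\psi(\sqrt Ny)\,\sZ^\theta(\dd x,\dd y).
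\]
Let $d_K(X,Y)$ be the supremum of $|\bbE f(X)-\bbE f(Y)|$ over $f\in C^K(\R^d)$ whose partial derivatives of orders $1,\dots,K$ are bounded by one. Mollifying Lipschitz functions gives
\begin{equation}\label{W1}
W_1\le C\big(d_K+d_K^{1/K}\big).
\end{equation}

\begin{theorem}\label{thm:rate}
Fix $\eta,A,d$ and let $K=\lceil6/\eta\rceil$. For all small $\beta$, all even $N\in[T/A,T^A]$ and all $r$-regular pairs $(\varphi_i,\psi_i)_{i\le d}$, with $\theta=\log(N/T)$,
\[
d_K\Big(\big(\log Z_N(\varphi_i,\psi_i)\big)_{i\le d},\ \big(\log\sZ_N^\theta(\varphi_i,\psi_i)\big)_{i\le d}\Big)
\le T^{20\eta}\Big(\frac1{r^2}+\frac N{T^2}\Big).
\]
\end{theorem}

In the critical window, with $r=\sqrt T$, the error is $N^{-1+o(1)}$. We know of no earlier polynomial rate in Theorem \ref{thm:CSZ}.

Our approach is to compare the polymer with a second one on a grid of half the mesh, and then to iterate. The two are exchanged one time slab at a time. Lindeberg arguments are central to \cite{CSZ23}, an exchange over time intervals is used in \cite{T24}, and in dimension $1+1$ such arguments were taken beyond the critical window in \cite{KQ18}. To reach the optimal error we use slabs slightly shorter than $T$ and match arbitrarily many moments.

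This needs two estimates. The first says that a polymer of any polynomial length remains spread out below the scale $\sqrt T$. Its proof is a multiscale bound on slopes, in the spirit of the velocity bound of \cite{KKS05}. The second says that all moments of a slab of length $m$ agree on the two grids up to $m^{-1+o(1)}$. Here we use the resolvent expansion of the delta-Bose gas \cite{DFT94,DR04,GQT21} (see also \cite{GH21}) in weighted spaces, which gain almost one derivative on each side. For Theorem \ref{thm:lower} we show that the third moment of the disorder contributes with a definite sign.

Theorem \ref{thm:lower} exhibits a shift of the mean. It leaves open whether the approximation persists for $\hat\beta\ge\sqrt2$ after a disorder-dependent recentring. Our results also do not identify the fluctuations of the SHF as $\theta\to\infty$.

Section \ref{sec:aux} collects the estimates on partition functions. Theorem \ref{thm:rate} is proved in Section \ref{sec:upper}, Theorem \ref{thm:main} in Section \ref{sec:balls} and Theorem \ref{thm:lower} in Section \ref{sec:lower}.

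\section{Auxiliary results on partition functions}\label{sec:aux}

From now on $T$ is large. Constants $c,C$ may depend on the fixed parameters, but not on $T,N,r$ or the test functions. An event holds \emph{with overwhelming probability} (w.o.p.) if its complement has probability $O(T^{-C})$ for every $C$. We write $\xi=w-1$.

In this section different time layers may carry different laws. Each layer either has weights of variance $\sigma^2$, built from one of finitely many bounded or Gaussian laws, or has all weights equal to one.

The bounds in the first lemma are of a known type; see \cite{LyZ23} for (a). We prove them because we need bridges with a drift and mixed layers. The collision expansion follows \cite{CZ23,LZ24}, and the argument for negative moments follows \cite{CH02,CSZ20}.

\begin{lemma}\label{lem:mom}
For every $\gamma\in(0,1)$ there is $\delta\in(0,\frac14)$ such that the following holds for all $h\in\N$, $\kappa>0$ and $1\le n\le T^{1-\gamma}$.
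\begin{itemize}
\item[(a)] The $h$-th moments of $\sum_yZ_{0,n}(x,y)$ and of $\sum_xZ_{0,n}(x,y)$ are at most $T^\kappa$.
\item[(b)] If $|y-x|\le\delta n$, then $W=Z_{0,n}(x,y)/q_n(y-x)$ satisfies
\[
\bbE W^h\le T^\kappa,\qquad\bbE W^2\le C,\qquad\bbE W^{-h}\le C.
\]
\end{itemize}
\end{lemma}

\begin{proof}
Take $h$ independent walks, exponentially tilted to have a common mean step of length at most $\delta$. A \emph{collision} is a pair $(i,I)$, with $0\le i\le n$ and $I=\{a,b\}$, such that $S^a_i=S^b_i$. Let $\mathcal L$ be the number of collisions and $g=(1+\gamma/2)\sigma^2$. Let $\mathcal K$ be the supremum of $\E(1+g)^{\mathcal L}$ over starting points and tilts. We claim that
\begin{equation}\label{K}
\mathcal K\le T^\kappa\ \text{ for every }\kappa>0,\qquad\text{and}\qquad\mathcal K\le C\ \text{ if }h=2.
\end{equation}

By the local limit theorem, two walks with the same starting point have on average at most $\frac{(1+o(1))\log n}{\pi(1-4\delta^2)}+C$ later meetings. For small $\delta$, this number times $g$ is at most $1-\gamma/4$.

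Expand $(1+g)^{\mathcal L}$ as a sum over sets of collisions, ordered by time and then by a fixed order of the pairs. Group consecutive collisions of the same pair into \emph{runs}. Suppose there are $j$ runs. Let $d_i\ge0$ be the time between the end of run $i-1$ (time $0$ if $i=1$) and the start of run $i$, and set $d_0=0$.

We sum out the runs from the last one backwards. The collisions of run $i$ after its first one contribute at most $4/\gamma$. One walk of run $i$ takes no part in run $i-1$, so it is unconstrained for a time at least $d_i+d_{i-1}$. Given the other walks and its own earlier path, the first collision of run $i$ thus has probability at most $C/(1+d_i+d_{i-1})$. Hence
\[
\mathcal K\le1+\sum_{j\ge1}(Cg)^j\sum_{0\le d_1,\dots,d_j\le n}\ \prod_{i=1}^j\frac1{1+d_i+d_{i-1}}.
\]
If $h=2$ only $j=1$ occurs, and $g\log(2+n)\le C$. In general, take $\kappa<1$, insert the factor $(\frac{1+n}{1+d_j})^\kappa\ge1$, and use $j$ times the inequality
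\[
\sum_{a\ge0}\frac{(1+a)^{-\kappa}}{1+a+b}\le C(1+b)^{-\kappa}.
\]
Since $g\to0$, this proves \eqref{K}.

Let $g_1=(1+\gamma/4)\sigma^2$. As $\log\bbE w^j=\binom j2\sigma^2(1+o(1))$, we have $\bbE w^j\le(1+g_1)^{\binom j2}$ for $j\le h$. This gives (a).

For (b), tilt the walks to have mean step $(y-x)/n$. This does not change the bridge, and each walk now ends at $y$ with probability at least $c/n$. A set of $j$ collisions leaves a free time interval of length at least $n/(j+1)$. Bound the $h$-particle kernel across it by $(C(j+1)/n)^h$, and read the rest of the paths forwards from $x$ and backwards from $y$. Since $(j+1)^hg_1^j\le Cg^j$, we get
\[
\E_{\rm bridges}(1+g_1)^{\mathcal L}\le C\mathcal K^2.
\]
This bounds $\bbE W^h$ and $\bbE W^2$. With two bridges it also gives
\[
\bbE\big[W^2|\nabla_\omega\log W|^2\big]\le2\sigma^2\,\E_{\rm bridges}\big[\mathcal L(1+\sigma^2)^{\mathcal L}\big]\le C.
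\]
By the Paley--Zygmund and Markov inequalities, the set $\{W\ge\frac12,\ |\nabla\log W|\le C\}$ has probability at least $c$. Since $\log W$ is convex in $\omega$, this set is at distance at least $t/C$ from the convex set $\mathcal B=\{W\le e^{-t}/2\}$. For convex sets and independent bounded or Gaussian coordinates, Maurey's inequality \cite{M91} states that $\bbP(\mathcal B)\,\bbE\, e^{c\,\mathrm{dist}(\omega,\mathcal B)^2}\le1$. So $\bbP(\mathcal B)\le Ce^{-ct^2}$, which bounds the negative moments.
\end{proof}

By (a), Cauchy--Schwarz and Hoeffding's inequality, for $n\le T^{1-\gamma}$ and all $x,y$,
\begin{equation}\label{jump}
\|Z_{0,n}(x,y)\|_{L^h}\le T\,q_n(y-x)^{1/(2h)}\le T\,e^{-|y-x|^2/(hn)}.
\end{equation}

Now let $(\varphi,\psi)$ be $r$-regular, let $N\le T^A$, and put
\[
u_n(y)=\sum_x\varphi(x)Z_{0,n}(x,y),\qquad v_n(x)=\sum_yZ_{n,N}(x,y)\psi(y),\qquad L_n=\min(r^2+n,T)^{1/2}.
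\]

\begin{lemma}\label{lem:reg}
For every $\kappa>0$, w.o.p.\ the following hold for all $n\le N$ and all $x,y$ within distance $T^{6A}$ of $x_0$:
\[
\Big|\log\frac{u_n(x)}{u_n(y)}\Big|\le\kappa\log T+\frac{T^{2\eta}}{L_n}|x-y|,\qquad
\Big|\log\frac{v_n(x)}{v_n(y)}\Big|\le\kappa\log T+T^{\kappa-1/2}|x-y|.
\]
\end{lemma}

\begin{proof}
We treat $u$. The proof for $v$ is the same with time reversed, $r=\sqrt T$, and $\kappa/2$ in place of $\eta$.

Let $\gamma=\eta/2$, $M=\lceil T^{1-\gamma}\rceil$ and $D=\log^2T$. Let $n_0$ be the least even integer above $r^2T^{-\gamma}$. By \eqref{R1}, $P^{n_0}\varphi$ is comparable to $\varphi$. We may therefore insert $n_0$ layers of unit weights at the start and relabel time. It then suffices to prove the bound for $n\ge n_0$, with slope $CT^\eta\log T/\sqrt{\min(n,T)}$.

We work in the region $|x-x_0|_\infty\le T^{7A}-n$, which contains the past of each of its points.

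\emph{Kernel bounds.} Take $\delta$ from Lemma \ref{lem:mom} with $\gamma/2$. By that lemma, Markov's inequality and a union bound, the following hold w.o.p.\ in a neighbourhood of the region, where $W=Z_{m,m+k}(x,y)/q_k(y-x)$:
\begin{itemize}
\item $W\le e^D$ for all $k,x,y$;
\item $T^{-\kappa/3}\le W\le T^{\kappa/3}$ if $k\le2M$ and $|y-x|\le\delta k$.
\end{itemize}
They imply $W\ge e^{-Dk/M}$ if $k\ge M$ and $|y-x|\le\delta k/2$. Indeed, cut the time interval into pieces with lengths in $[M,2M]$, and force the path through lattice points nearest to the straight segment. For the walk tilted along the segment, each piece has probability at least $c/M$.

\emph{One step.} Say that $u$ is of \emph{type $(b,a)$} if $|\log u(x)-\log u(y)|\le b+a|x-y|$. Suppose that $u_m$ is of type $(b,a)$ with $b\ge D$. Let $a'=C_0(a+\sqrt{b/k})$ with $C_0$ large, and suppose that $a'\le\delta/2$. Jensen's inequality gives $P^ku_m(y)\ge u_m(y)e^{-b-a\sqrt k}$. With Hoeffding's inequality this yields
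\begin{equation}\label{tail}
\sum_{|x-y|>a'k}u_m(x)q_k(y-x)\le Cu_m(y)e^{b-ca'^2k}\le e^{-3b}P^ku_m(y).
\end{equation}
For $|z|\le a'k$ and a unit lattice vector $e$, the binomial formula gives $q_k(z)\le e^{Ca'}q_k(z+e)$. Since $e^{-3b}\le a'$, it follows from \eqref{tail} that $P^ku_m$ is of type $(0,Ca')$.

By \eqref{tail} and the kernel bounds, $u_{m+k}$ is within a factor $2\Lambda$ of $P^ku_m$. Here we may take $\Lambda=e^{Dk/M}$ if $k\ge M$, and $\Lambda=T^{\kappa/3}$ if $k\le2M$. Therefore
\begin{equation}\label{step}
u_{m+k}\ \text{ is of type }\ \big(2\log(2\Lambda),\ C(a+\sqrt{b/k})\big).
\end{equation}

\emph{Iteration.} By \eqref{R2}, $u_0$ is of type $(D,T^{\eta-1/2})$. If $n_0\le n\le2M$, one application of \eqref{step} from time $0$ finishes the proof.

For larger $n$, let $M_i=M\lceil T^\gamma\rceil^i$. Let $i_*$ be the first index $i\ge1$ with $M_i\ge N+n_0$; it is bounded independently of $T$. We claim that, for $1\le i\le i_*$, every $u_n$ with $n\ge M$ is of type
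\[
\big(6DM_i/M,\ C_iT^{\eta-1/2}\big).
\]
Argue by downward induction on $i$. If $n\le2M_i$, which always holds for $i=i_*$, apply \eqref{step} from time $0$. Otherwise apply it from time $n-M_i\ge M$, using the claim for $i+1$. In both cases $b/k\le CDT^\gamma/M\le T^{2\eta-1}$, so the claim follows. Finally, for $n>2M$, apply \eqref{step} from time $n-M$ with the claim for $i=1$ and $\Lambda=T^{\kappa/3}$.
\end{proof}

Two crude bounds complete this lemma. First, w.o.p.\ $|\log w_{n,x}|\le\log(T+|x-x_0|)$ for all $n\le N$ and all $x$. On this event $|\log(u_n/\varphi)(x)|$ and $|\log(v_n/\psi)(x)|$ are at most $CT^A\log(T+|x-x_0|)$. By \eqref{R3}, for $x',y'$ within distance $2$ of $x_0$,
\begin{equation}\label{far}
\sum_{|x-x_0|\ge T^{5A}}\ \sum_{|y-x|\le2T^A}u_m(x)v_n(y)\le e^{-T}u_m(x')v_n(y').
\end{equation}
Second, every partition function below, divided by $\varphi(x_0)\psi(x_0)$, has a logarithm with $L^2$ norm at most $T^C$. This follows from Jensen's inequality for the negative part and the first moment for the positive part. The complement of an event that holds w.o.p.\ is therefore negligible in our comparisons.

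For $1\le n\le N$ define
\begin{equation}\label{p}
p_n(y)=\frac{Pu_{n-1}(y)v_n(y)}{\langle Pu_{n-1},v_n\rangle},\qquad\text{so that}\qquad
Z_N(\varphi,\psi)=\langle Pu_{n-1},v_n\rangle\sum_yp_n(y)w_{n,y}.
\end{equation}
The probability vector $p_n$ does not depend on layer $n$. By Lemma \ref{lem:reg} and \eqref{far},
\begin{equation}\label{pmax}
\max_yp_n(y)\le T^{5\eta}L_n^{-2}\qquad\text{w.o.p.}
\end{equation}

\begin{lemma}\label{lem:match}
Let $X,X'$ be random vectors in $(0,\infty)^d$ and let $k\ge2$. Suppose that their coordinates are within $\delta$ of $1$ in $L^{2k}$, and that the logarithms of the coordinates have $L^2$ norm at most $B$. Then
\[
d_k(\log X,\log X')\le C\max_{|\mathbf a|<k}\big|\bbE X^{\mathbf a}-\bbE X'^{\mathbf a}\big|+C(1+B)\delta^k,
\]
where $\mathbf a$ ranges over multi-indices.
\end{lemma}

\begin{proof}
The Taylor polynomial of degree $k-1$ of $x\mapsto f(\log x)-f(0)$ at $(1,\dots,1)$ has bounded coefficients. The remainder is at most $C|x-1|^k(1+|\log x|)$. This follows from Taylor's theorem if $|x-1|\le\frac12$, and from the Lipschitz bound on $f$ otherwise. Now apply Cauchy--Schwarz.
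\end{proof}

\section{Upper bound}\label{sec:upper}

The \emph{refinement} of a Gaussian polymer with parameters $(T,N)$ is the Gaussian polymer $Z'$ with parameters $(4T,4N)$. Theorem \ref{thm:rate} reduces to the following estimate.

\begin{proposition}\label{prop:step}
Under the assumptions of Theorem \ref{thm:rate}, each of the following operations changes the law of $(\log Z_N(\varphi_i,\psi_i))_{i\le d}$ by at most $\mathcal E:=T^{15\eta}(r^{-2}+NT^{-2})$ in the distance $d_K$:
\begin{itemize}
\item[(a)] replacing the disorder by Gaussian disorder with the same $\sigma^2$;
\item[(b)] for Gaussian disorder, replacing $Z_N(\varphi_i,\psi_i)$ by $\frac14Z'_{4N}\big(\varphi_i(\cdot/2),\psi_i(\cdot/2)\big)$.
\end{itemize}
\end{proposition}

\begin{proof}[Proof of Theorem \ref{thm:rate}]
Apply (a) once and (b) repeatedly. The assumptions are preserved when $(T,N,r)$ becomes $(4T,4N,2r)$ and the test functions are dilated by $2$. So the $j$-th refinement costs at most $4^{-(j-1)(1-15\eta)}\mathcal E$. By \eqref{W1}, the laws converge in $W_1$ to a law at $d_K$-distance at most $C\mathcal E$ from the initial one.

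After $j$ refinements the polymer has length $4^jN$, and the value of $\theta$ is unchanged. The observable is $N$ times the integral of $\varphi_i(\sqrt Nx)\psi_i(\sqrt Ny)$ against the measure in Theorem \ref{thm:CSZ}. By \eqref{R1}, \eqref{R3} and Hoeffding's inequality, the expected contribution from outside a large compact set is small, uniformly in $j$. Hence the limit is the law of $(\log\sZ^\theta_N(\varphi_i,\psi_i))_{i\le d}$.
\end{proof}

It remains to prove the proposition. We will use
\begin{equation}\label{sumL}
\sum_{n=0}^NL_n^{-4}\le C\big(r^{-2}+NT^{-2}\big).
\end{equation}

\begin{proof}[Proof of Proposition \ref{prop:step}(a)]
Replace the layers one at a time. When replacing layer $n$, condition on the others and use \eqref{p}. Let $X_i=\sum_yp_n^i(y)w_{n,y}$ and $p_*=\max_{i,y}p^i_n(y)$. The mixed moments of $X$ of order at most two are the same for both laws, and those of order three differ by at most $Cp_*^2$. Also $\|X_i-1\|_{L^8}\le C\sqrt{p_*}$, and $\|\log X_i\|_{L^2}\le C$ by Jensen's inequality. By Lemma \ref{lem:match} with $k=4$, the replacement costs at most $Cp_*^2$. Conclude by \eqref{pmax} and \eqref{sumL}.
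\end{proof}

\subsection{Moments on two lattices}

We draw the refinement on a grid of half the mesh, with four steps per unit time. At even times the two polymers then live on $\ve\Z^2$, with $\ve=1$ and $\ve=\frac12$. On $\ve\Z^2$ we use
\[
\langle f,g\rangle=\ve^2\sum_xf(x)\overline{g(x)},\qquad \hat f(k)=\ve^2\sum_xf(x)e^{-ik\cdot x},\qquad k\in\bbT_\ve:=(-\pi/\ve,\pi/\ve]^2.
\]
Let $J$ be bilinear interpolation from $\Z^2$ to $\frac12\Z^2$, and let $J^*$ be its adjoint. Then
\begin{equation}\label{J}
\widehat{Jf}=\chi\hat f,\qquad
\widehat{J^*g}(k)=\sum_{k'\in\bbT_{1/2},\ k'-k\in2\pi\Z^2}\chi(k')\hat g(k'),\qquad
\chi(k)=\prod_{c=1}^2\cos^2(k^c/4),
\end{equation}
where superscripts denote coordinates. For even $m$, $f$ on $\Z^2$ and $g$ on $\frac12\Z^2$, the two versions of a slab are
\[
\sA(f,g)=\sum_{x,y\in\Z^2}f(x)Z_{0,m}(x,y)J^*g(y),\qquad
\sB(f,g)=\frac14\sum_{x,y\in\frac12\Z^2}Jf(x)Z'_{0,4m}(2x,2y)g(y).
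\]

\begin{lemma}\label{lem:two}
Fix $h\in\N$ and $s\in(0,1)$. For Gaussian disorder, even $m\in[2,T^{1-\eta}]$ and finitely supported real $f_i,g_i$,
\[
\Big|\bbE\prod_{i=1}^h\sA(f_i,g_i)-\bbE\prod_{i=1}^h\sB(f_i,g_i)\Big|\le Cm^{-s}\prod_{i=1}^h\|f_i\|_2\|g_i\|_2 .
\]
\end{lemma}

\begin{proof}
Assume that all the norms equal one. Put
\[
\Phi_1=\otimes_if_i,\qquad\Phi_{1/2}=\otimes_iJf_i,\qquad\Psi_1=\otimes_iJ^*g_i,\qquad\Psi_{1/2}=\otimes_ig_i .
\]
We have $\chi(k)=1+O(|k|^2)$, and $\chi(k')=O(|k|^2)$ at the three other points in \eqref{J}. So there are $2\pi$-periodic functions $a_i\ge0$, with $\|a_i\|_{L^2(\bbT_{1/2})}\le C$, such that
\begin{equation}\label{data}
|\hat\Phi_\ve(k)|\le\prod_ia_i(k_i),\qquad
|\hat\Phi_1(k)-\hat\Phi_{1/2}(k)|\le C|k|^2\prod_ia_i(k_i)\quad\text{on }\bbT_1^h.
\end{equation}
The same holds for $\Psi$. We drop the index $\ve$ when possible.

\emph{Step 1: the resolvent series.}
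Let $\ve=1$ first. Shifting the walk by $(\frac n2,\frac n2)$ makes its steps uniform on $\{0,1\}^2$, with $h$-particle multiplier $\prod_{j,c}\frac12(1+e^{-ik_j^c})$. Let $\bar k\in\bbT_1$ represent the total momentum $\sum_jk_j$. After an even number of steps, the shift is undone by a factor $e^{i(\bar k^1+\bar k^2)/2}$ per step, and this factor commutes with the interaction. We may therefore take the free step $\mathsf P$ to have the multiplier
\[
\st(k)=e^{i(\bar k^1+\bar k^2)/2}\prod_{j,c}\frac{1+e^{-ik_j^c}}2=\pm\prod_{j,c}\cos(k_j^c/2).
\]
The sign is $+$ near $k=0$. Thus $\st$ is real, $\st\ge-1+c$ and $1-\st\ge c|k|^2$. For general $\ve$ the multiplier is $\st(\ve k)$.

For a pair $I=\{i,j\}$, let $\tau_I$ be the restriction to $\{x_i=x_j\}$. Multiplication by the indicator of this set equals $\ve^2\tau_I^*\tau_I$. Gaussian disorder has $\bbE w^j=(1+\sigma^2)^{\binom j2}$, so the two moments in the lemma are
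\[
\big\langle(V\mathsf P)^{m/\ve^2}\Phi,\Psi\big\rangle,\qquad V=\prod_I(1+\sigma_\ve^2\ve^2\tau_I^*\tau_I),\qquad\frac\pi{\sigma_\ve^2}=\log\frac T{\ve^2}+\alpha .
\]
Let $G=\ve^2(1-e^{-\ve^2z}\mathsf P)^{-1}$ and $G^+=G-\ve^2$. Group collisions into runs as in Lemma \ref{lem:mom}. For $\operatorname{Re}z=8$ this gives the absolutely convergent series
\begin{equation}\label{series}
\begin{split}
\mathcal G_\ve(z)&:=\ve^2\sum_{n\ge0}e^{-n\ve^2z}\langle(V\mathsf P)^n\Phi,\Psi\rangle\\
&=\langle G\Phi,\Psi\rangle+\sum_{j\ge1}\ \sum_{I_1,\dots,I_j}\big\langle U_{I_j}Q_{I_jI_{j-1}}\cdots Q_{I_2I_1}U_{I_1}\,\tau_{I_1}G^+\Phi,\ \tau_{I_j}G^*\Psi\big\rangle .
\end{split}
\end{equation}
Here consecutive pairs are distinct and $U_I=(\sigma_\ve^{-2}-\tau_IG^+\tau_I^*)^{-1}$. Also $Q_{II'}=\tau_IG\tau_{I'}^*$ if $I'$ precedes $I$ in the order of pairs, and $Q_{II'}=\tau_IG^+\tau_{I'}^*$ otherwise.

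We study this series on
\[
\Omega=\big\{z:\ \tfrac1m-\min(|\operatorname{Im}z|,c_0)\le\operatorname{Re}z\le8,\ \ |\operatorname{Im}z|\le\pi/\ve^2\big\},
\]
where $c_0>0$ is so small that $-e^{-c_0}<\inf\st$. On $\Omega$ we have $|\arg z|\le3\pi/4$ and $|z|\ge1/(2m)$. With $\rho=|z|+|k|^2$, Taylor expansion near $z=0$ and compactness elsewhere give
\begin{equation}\label{G}
|G|+|G^+|\le C/\rho,\qquad G=(z+|k|^2/8)^{-1}+O(1).
\end{equation}

Let $k_I\in\bbT_\ve^{h-1}$ be obtained from $k$ by replacing $k_i,k_j$ with their sum $p$. In Fourier variables, $\tau_I$ integrates over one momentum of the pair at fixed $k_I$. Put $\rho_I=|z|+|k_I|^2$, and let $\mathcal H^{\pm s}$ be the $L^2$ space on $\bbT_{1/2}^{h-1}$ with weight $\rho_I^{\pm s}$. Objects with $\ve=1$ are extended by zero outside $\bbT_1^{h-1}$. We write $\Delta$ for the difference between the versions with $\ve=1$ and $\ve=\frac12$, taken when $|\operatorname{Im}z|\le c_0$.

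\emph{Step 2: the factors $U_I$.}
The operator $\tau_IG^+\tau_I^*$ is a multiplier $R$. Let $\zeta=z+|p|^2/16+\sum_{l\notin I}|k_l|^2/8$, so that $|\zeta|$ is comparable to $\rho_I$. We claim that, for a constant $c_1$ independent of $\ve$,
\begin{equation}\label{Rexp}
R=-\frac1\pi\log(\ve^2\zeta)+c_1+O\big(\rho_I\log(2+1/\rho_I)\big).
\end{equation}
By scaling we may take $\ve=1$, and by \eqref{G} we may take $\rho_I$ small. Write the momenta of the pair as $p/2\pm q$ with $q\in\bbT_1$. The pair contributes $\prod_c\frac12(\cos\frac{p^c}2+\cos q^c)$ to $\st$. With $e(q)=1-\prod_c\cos^2(q^c/2)=|q|^2/4+O(|q|^4)$, we get
\[
1-e^{-z}\st=\zeta+e(q)+O\big(\rho_I(\rho_I+|q|^2)\big).
\]
Both $1-e^{-z}\st$ and $\zeta+e(q)$ have modulus at least $c(\rho_I+|q|^2)$. So, up to the error in \eqref{Rexp},
\[
R+1=\frac1{(2\pi)^2}\int_{\bbT_1}\frac{\dd q}{\zeta+e(q)}.
\]
The $\zeta$-derivative of the right side is $-1/(\pi\zeta)+O(\log(1/|\zeta|))$ in the sector. Integrating proves \eqref{Rexp}.

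The terms in $\log\ve$ cancel in $\sigma_\ve^{-2}-R$, leaving $\frac1\pi\log(T\zeta)+\frac\alpha\pi-c_1$ and the error. Since $T|\zeta|\ge cT^\eta$, we obtain $|U_I|\le C/\log T$ and $|\Delta U_I|\le C\rho_I/\log T$. As $\rho_I$ is bounded,
\begin{equation}\label{U}
\|U_I\|_{\mathcal H^{\pm s}\to\mathcal H^{\pm s}}+\|\Delta U_I\|_{\mathcal H^{s}\to\mathcal H^{-s}}\le C/\log T .
\end{equation}

\emph{Step 3: the factors $Q_{II'}$.} We show that
\begin{equation}\label{Q}
\|Q_{II'}\|_{\mathcal H^{\pm s}\to\mathcal H^{\pm s}}+\|\Delta Q_{II'}\|_{\mathcal H^{s}\to\mathcal H^{-s}}\le C .
\end{equation}
The bilinear form of $Q_{II'}$ is a constant times $\int_{\bbT_\ve^h}f(k_I)G(k)g(k_{I'})\,\dd k$, possibly with $G^+$ for $G$. We may take $I=\{1,2\}$, and $I'=\{2,3\}$ or $\{3,4\}$. In these two cases put
\[
\lambda=(k_1+k_2+k_3,k_4,\dots)\qquad\text{or}\qquad\lambda=(k_1+k_2,k_3+k_4,k_5,\dots).
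\]
Automorphisms of the tori identify $k$, $k_I$ and $k_{I'}$ with $(\lambda,k_1,k_3)$, $(\lambda,k_3)$ and $(\lambda,k_1)$. They preserve measure, and they preserve distances up to constants. Hence
\[
\frac1\rho\Big(\frac{\rho_I}{\rho_{I'}}\Big)^{\pm s/2}\le\frac C{|k_1|^2+|k_3|^2}\max\Big(\frac{|k_1|}{|k_3|},\frac{|k_3|}{|k_1|}\Big)^s .
\]
The right side is a bounded kernel on $L^2(\R^2)$, by Schur's test with the function $1/|k|$, because
\[
\int_0^\infty\frac{\max(t,1/t)^s}{1+t^2}\,\dd t<\infty.
\]
Integrating in $\lambda$ gives the first bound in \eqref{Q}.

For the second, note that the two forms have the same parametrisation for small $|k|$, where $\Delta G=O(1)$. For all other $k$ each multiplier is itself $O(1)$. The difference of the forms is thus at most
\[
C\sum_\ve\int_{\bbT_\ve^h}|f(\lambda,k_3)|\,|g(\lambda,k_1)|\,\dd\lambda\,\dd k_1\,\dd k_3\le C\|f\|_{\mathcal H^s}\|g\|_{\mathcal H^s}.
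\]
We used Cauchy--Schwarz and the local integrability of $|k|^{-2s}$ on $\R^2$.

\emph{Step 4: the ends.}
Let $I=\{1,2\}$ and $F=\tau_IG^+\Phi$. Since $\rho\ge c(\rho_I+|k_1|^2)$, Cauchy--Schwarz gives $|\hat F|^2\le C\rho_I^{-1}\int|\hat\Phi|^2\dd k_1$. Splitting according to the size of $|k|$ as in Step 3, \eqref{data} and \eqref{G} give
\[
|\Delta\hat F|\le C\int_{\bbT_{1/2}}a_1(k_1)a_2(p-k_1)\,\dd k_1\prod_{l\ge3}a_l(k_l)\le C\prod_{l\ge3}a_l(k_l).
\]
As $|p|^{-2s}$ is locally integrable, we conclude that
\begin{equation}\label{ends}
\|F\|_{\mathcal H^s}\le C|z|^{(s-1)/2},\qquad\|\Delta F\|_{\mathcal H^{-s}}\le C .
\end{equation}
The same holds for $\tau_IG^*\Psi$. Likewise $|\langle G\Phi,\Psi\rangle|\le C/|z|$ and $|\Delta\langle G\Phi,\Psi\rangle|\le C$.

\emph{Step 5: summation.}
By \eqref{U}--\eqref{ends}, the series \eqref{series} converges uniformly on $\Omega$ and is $O(m)$ there. In a term with $j$ runs, replace the $2j+1$ factors one at a time. Measure the factors before the replaced one in $\mathcal H^s$, and those after it in the dual space $\mathcal H^{-s}$. This gives
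\[
|\Delta\mathcal G(z)|\le C+\sum_{j\ge1}(2j+1)\Big(\frac C{\log T}\Big)^j|z|^{s-1}\le C|z|^{s-1}.
\]
The moment equals $\frac1{2\pi i}\int e^{mz}\mathcal G_\ve(z)\,\dd z$ over the right side of $\Omega$. The integrand is analytic and has period $2\pi i/\ve^2$, so we may move the contour to the left side of $\Omega$. The part with $|\operatorname{Im}z|\ge c_0$ contributes $O(me^{-c_0m})$. On the remaining part, the two integrals differ by at most
\[
C\int_0^{c_0}e^{-my}(m^{-1}+y)^{s-1}\,\dd y\le Cm^{-s}.\qedhere
\]
\end{proof}

\subsection{Exchanging the slabs}

\begin{proof}[Proof of Proposition \ref{prop:step}(b)]
Take the two environments independent, and suppress the index $i$. Let $u_n$ be the forward solution on the coarse grid. Let $v'_n$ be the backward solution on the fine grid at time $n$, that is, at fine step $4n$. For even $n$ put $H_n=\langle Ju_n,v'_n\rangle$.

Both $J$ and $J^*$ reproduce affine functions. By \eqref{R1}, $J\varphi=(1+O(r^{-2}))\varphi$ and $J^*\psi=(1+O(T^{-1}))\psi$. So $\log H_N$ and $\log H_0$ are the two quantities to be compared, up to $O(r^{-2})$.

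Partition $[0,N]$ into intervals $[n,n+m]$ with even endpoints and with $m$ within a factor $4$ of $L_n^2T^{-6\eta}$. Fix one interval, and condition on $\mu=u_n$ and $\nu=v'_{n+m}$. Then $H_{n+m}$ and $H_n$ have the laws of $\sA(\mu,\nu)$ and $\sB(\mu,\nu)$, jointly in $i$. Let $\kappa=\eta/(10K)$. We may assume that $\mu$ and $\nu$ satisfy Lemma \ref{lem:reg}, each on its own grid, and also \eqref{far}, whose proof is unchanged.

Tile the plane by squares $\Lambda$ of side $\ell=\lfloor L_nT^{-2\eta}\rfloor$, and keep those that meet $B(x_0,T^{5A})$. Note that $\sqrt m/\ell\le CT^{-\eta}$. Let $3\Lambda$ be the concentric square of side $3\ell$, and put
\[
\mu_\Lambda=\mu\ind_\Lambda,\qquad\nu_\Lambda=\nu\ind_{3\Lambda},\qquad z_\Lambda=\bbE\sA(\mu_\Lambda,\nu_\Lambda),\qquad\bar z=\sum_\Lambda z_\Lambda .
\]
On $3\Lambda$ both $\mu$ and $\nu$ vary by a factor at most $CT^\kappa$. Hence
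\begin{equation}\label{flat}
\|\mu_\Lambda\|_2\|\nu_\Lambda\|_2\le C\ell^2\|\mu_\Lambda\|_\infty\|\nu_\Lambda\|_\infty\le T^{3\kappa}z_\Lambda .
\end{equation}

We check the hypotheses of Lemma \ref{lem:match} for $X=\sA(\mu,\nu)/\bar z$ and $X'=\sB(\mu,\nu)/\bar z$. The difference $\sA(\mu,\nu)-\sum_\Lambda\sA(\mu_\Lambda,\nu_\Lambda)$ comes from the far region in \eqref{far} and from displacements $|y-x|\ge\ell/2$. For such displacements $|y-x|^2/m\ge cT^{2\eta}|y-x|/\ell$, whereas $\nu(y)/\nu(x)\le CT^\kappa e^{|y-x|/\ell}$. By \eqref{jump}, the $L^h$ norm of the difference is $O(T^{-C}\bar z)$ for all $h$ and $C$. The same holds for $\sB$.

Now expand a mixed moment of order less than $K$ over the squares. Apply Lemma \ref{lem:two} with $s=1-\eta$, and then \eqref{flat}. Since the weights $z_\Lambda/\bar z$ sum to one, the moments of $X$ and $X'$ differ by at most
\begin{equation}\label{momdiff}
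CT^{3K\kappa}m^{\eta-1}\le T^{2\eta}/m .
\end{equation}

Next, let $\tilde u$ be the forward solution in the slab started from $\mu_\Lambda$. Then
\[
\sA(\mu_\Lambda,\nu_\Lambda)-z_\Lambda=\sum_{j=1}^m\sum_y\xi_{j,y}\,P\tilde u_{j-1}(y)\,P^{m-j}J^*\nu_\Lambda(y)
\]
is a sum of martingale differences. Burkholder's inequality and Lemma \ref{lem:mom}(a) bound its $L^{2K}$ norm by
\[
CT^\kappa\sqrt m\,\|\mu_\Lambda\|_\infty\|\nu_\Lambda\|_2\le CT^{4\kappa-\eta}z_\Lambda.
\]
The same holds for $\sB$ about its own mean, and the means are compared in \eqref{momdiff}. So $X$ and $X'$ are within $T^{-\eta/2}$ of $1$ in $L^{2K}$. By Jensen's inequality their logarithms have $L^2$ norm at most $Cm\le T$.

Since $K\eta/2\ge3$, Lemma \ref{lem:match} shows that the exchange of this slab costs at most $CT^{2\eta}/m$. By \eqref{sumL}, the total over all slabs is at most
\[
CT^{2\eta}\sum_{n=0}^N\big(L_n^2T^{-6\eta}\big)^{-2}\le CT^{14\eta}\big(r^{-2}+NT^{-2}\big).\qedhere
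\]
\end{proof}

\section{Balls and points}\label{sec:balls}

Here $N\in[\epsilon T,T^{2-\epsilon}]$ is even and $\psi=1$, so that $v_0=Z_N(\cdot)$. We first treat balls that are large compared with the mesh. Then we show that the smallest scales contribute little.

\begin{lemma}\label{lem:large}
For every $\delta\in(0,\frac14)$, the last assertion of Theorem \ref{thm:main} holds for balls with radii in $[T^\delta,N]$.
\end{lemma}

\begin{proof}
Let $\eta=\min(\delta,\epsilon)/100$, $r=T^{20\eta}$ and $\kappa=\eta/4$. For a ball $B$ put $D(x)=\mathrm{dist}(x,B)$. Let $-\log\varphi$ be the convolution of
\[
\min(D/r,\ 3\log T)+T^{\eta-1/2}D
\]
with a fixed smooth probability density, rescaled to have support in $B(0,r)$. Then $(\varphi,1)$ is $r$-regular for a constant $A\ge1/\epsilon$. We claim that
\begin{equation}\label{soft}
\sum_x|\varphi(x)-\ind_B(x)|\,v_0(x)\le T^{-\eta}\sum_{x\in B}v_0(x)\qquad\text{w.o.p.}
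\end{equation}

Let $x$ be within $r'=4r\log T$ of $\partial B$. The set $B\cap B(x,T^\delta)$ has at least $cT^{2\delta}$ lattice points, and by Lemma \ref{lem:reg} we have $v_0\ge cT^{-\kappa}v_0(x)$ on it. Each lattice point lies in at most $CT^\delta r'$ of these sets. Such $x$ therefore contribute a fraction at most $CT^{\kappa-\delta}r'$.

At the other points of $B$ we have $\varphi=1$. At the other points outside $B$ we have $\varphi\le CT^{-3}\exp(-T^{\eta-1/2}D)$. Compare $v_0$ there with its value at a nearest lattice point of $B$. By Lemma \ref{lem:reg} and \eqref{far}, these points contribute a fraction at most $CT^{\kappa-2}$. This proves \eqref{soft}. The same argument applies to the refinement, with $\varphi(\cdot/2)$ and $2B$.

By \eqref{soft}, Proposition \ref{prop:step} and \eqref{W1}, operations (a) and (b) change the law of $(\log Z_N(\ind_{B_i},1))_{i\le d}$ by at most $T^{-c}$ in $W_1$. The hypotheses on $N$ and on the radii are preserved by refinement. We can therefore iterate, choosing new functions $\varphi$ each time, at total cost $CT^{-c}$.

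The limit is identified as in the proof of Theorem \ref{thm:rate}, since the mean measure of $\sZ^\theta$ gives no mass to the boundaries. It is $(\log N\sZ^\theta(\ind_{B_i/\sqrt N}))_{i\le d}$. Finally, the number of lattice points in $B_i$ is its area times $1+O(T^{-\delta})$.
\end{proof}

\begin{lemma}\label{lem:small}
There is $C$ such that, for every fixed $\delta\in(0,\frac1{40}]$ and uniformly in $1\le R\le T^\delta$,
\[
\bbE\big|\log\bar Z_N(B(0,R))-\log Z_N(0)\big|\le C\sqrt\delta+o(1).
\]
\end{lemma}

\begin{proof}
Let $M=2\lceil T^{1/4}\rceil$ and $m=\lceil T^{3\delta}\rceil\le M^{1/3}$. Condition on $v_M$. By Lemma \ref{lem:reg} we may assume that it varies by a factor at most $T$ on $B(0,2M)$. Put $\bar v=P^Mv_M(0)$.

Let $n\le m$ and $|z|\le2m$, and write $v_n(z)=\sum_yZ_{n,M}(z,y)v_M(y)$. For $|y|\le M^{2/3}$, the local limit theorem shows that $q_{M-n}(y-z)$ is comparable to $q_M(y)$. The other $y$ are negligible by \eqref{jump}. Lemma \ref{lem:mom}(b) with $\gamma=\frac12$ and convexity give
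\begin{equation}\label{vbar}
\|v_n(z)\|_{L^2}\le C\bar v,\qquad\|1/v_n(z)\|_{L^2}\le C/\bar v,
\end{equation}
with $C$ independent of $\delta$.

For $|x|\le R$, iterating $v_{n-1}=P(w_nv_n)$ gives
\[
v_0(x)=P^mv_m(x)+\sum_{n=1}^m\sum_zq_n(z-x)\,\xi_{n,z}\,v_n(z).
\]
The terms of the double sum are orthogonal, so its second moment is at most $C\bar v^2\sigma^2\log m\le C\delta\bar v^2$. Moreover,
\[
\|P^mv_m(x)-P^mv_m(0)\|_{L^2}\le C\bar vR/\sqrt m=o(\bar v).
\]
Hence $\|\bar Z_N(B(0,R))-Z_N(0)\|_{L^2}\le(C\sqrt\delta+o(1))\bar v$. Conclude with $|\log(a/b)|\le|a-b|(a^{-1}+b^{-1})$, Cauchy--Schwarz and \eqref{vbar}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Since $B(0,1)\cap\Z^2=\{0\}$, it suffices to prove the last assertion. Fix $\delta\le\frac1{200}$. Let $B_i^+$ be the ball concentric with $B_i$ whose radius is the larger of $T^\delta$ and the radius of $B_i$. By Lemmas \ref{lem:small} and \ref{lem:large}, the polymer vector for $(B_i)$ is within $C\sqrt\delta+o(1)$ of the SHF vector for $(B_i^+)$.

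It remains to compare the SHF vectors for $(B_i^+)$ and $(B_i)$. Choose $j$ with $T^{2\delta}\le2^j<2T^{2\delta}$, and consider the Gaussian polymer with parameters $(4^jT,4^jN)$. The balls $2^jB_i$ and $2^jB_i^+$ have radii at least $(4^jT)^\delta$. By Lemma \ref{lem:large}, this polymer approximates both SHF vectors up to $o(1)$.

If $B_i\ne B_i^+$, both dilated balls have radii at most $(4^jT)^{4\delta}$. By Lemma \ref{lem:small}, the two polymer vectors are within $C\sqrt\delta+o(1)$ of each other. Let $T\to\infty$ and then $\delta\to0$.
\end{proof}

\section{Lower bound}\label{sec:lower}

We use one further known result. By superadditivity, the free energy is $\mathsf F(\beta)=\sup_NN^{-1}\bbE\log Z_N(0)<0$. Berger and Lacoin \cite{BL17} proved that $\beta^2\log|\mathsf F(\beta)|\to-\pi$ as $\beta\to0$. In our notation,
\begin{equation}\label{BL}
\bbE\log Z_N^{\rm G}(0)\le-NT^{-1+o(1)}\qquad\text{for all }N.
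\end{equation}

\begin{proof}[Proof of Theorem \ref{thm:lower}]
Let $\eta=\epsilon/200$, $r=T^{1/2-\eta}$ and $\varphi(x)=\exp(-\sqrt{1+|x|^2/r^2})$. The pair $(\varphi,1)$ is $r$-regular with $A=3$. Under $\bbP_s$, $s\in[0,1]$, let each layer independently be Gaussian with probability $s$ and of type $\pm1$ otherwise. For $N\le N_1:=\lfloor T^{2+\epsilon}\rfloor-1$ put
\[
a_N(s)=\bbE_s\log Z_N(\varphi,1),\qquad e_N(s)=a_{N-1}(s)-a_N(s).
\]
Jensen's inequality gives $e_N\ge0$. By Lemma \ref{lem:reg} and \eqref{far}, w.o.p.\ $e^{-1}\le Z_N(\varphi,1)/Z_N(0)\le T^2$. Hence
\begin{equation}\label{point}
|a_N(s)-\bbE_s\log Z_N(0)|\le3\log T .
\end{equation}

Fix $1\le n\le N$ and condition on all layers but the $n$-th. With $p=p_n$ from \eqref{p}, put $X=\sum_yp(y)\xi_{n,y}$ and $I_k=\sum_yp(y)^k$.

We first bound $I_2$ from below. As in Lemma \ref{lem:match}, the conditional mean of $\log(1+X)$ is at least $-CI_2$. By concavity,
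\[
\log\langle Pu_{n-1},v_n\rangle\ge\frac14\sum_{b\in\{\pm1/2\}^2}\log\sum_xu_{n-1}(x)v_n(x+b).
\]
The field $v_n$ is stationary and independent of $u_{n-1}$. So each logarithm on the right has the law of $\log Z_{N-1}(\varphi,1)$. Taking expectations in \eqref{p} gives
\begin{equation}\label{overlap}
\bbE_sI_2\ge c\,e_N(s)\qquad\text{for every }n\le N.
\end{equation}

Next we compare the two laws of layer $n$. For $\pm1$ disorder $\xi=\pm\sigma$, so $\bbE\xi^3=0$. For Gaussian disorder $\bbE\xi^3=3\sigma^4+\sigma^6$. Expand $\log(1+X)$ to fourth order and bound the remainder as in Lemma \ref{lem:match}. The Gaussian conditional mean then exceeds the other one by
\[
(\sigma^4+\sigma^6/3)\,I_3+O\big(I_4+I_2^{5/2}\big).
\]
Since $I_2^2\le I_3$, the error is $O(I_3\sqrt{\max p})$. By \eqref{pmax}, $\max p\le T^{-1/2}$ w.o.p., and then the difference is at least $\frac12\sigma^4I_2^2$. The derivative $a_N'(s)$ is the sum over $n$ of the expectations of these differences. With \eqref{overlap} we obtain
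\begin{equation}\label{der}
a_N'(s)\ge c\,\sigma^4Ne_N(s)^2-1 .
\end{equation}

In particular $a_{N_1}(s)\le a_{N_1}(1)+1$. Since $a_0\ge0$, \eqref{BL} and \eqref{point} give $\sum_{N\le N_1}e_N(s)\ge N_1T^{-1-\eta}$ for every $s$. By Cauchy--Schwarz,
\[
\sum_{N=1}^{N_1}Ne_N(s)^2\ge\frac{N_1^2\,T^{-2-2\eta}}{1+\log N_1}.
\]
Integrate \eqref{der} over $s$ and average over $N\le N_1$. As $\sigma^2\sim\pi/\log T$, some $N\le N_1$ satisfies
\[
a_N(1)-a_N(0)\ge T^{\epsilon-3\eta}.
\]
Now apply \eqref{point}. If $N$ is odd, replace it by $N+1$, which changes each $\bbE\log Z_N(0)$ by at most $|\bbE\log w|\le1$.
\end{proof}

\end{document}
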